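\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=30mm]{geometry}

\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{definition}
\newtheorem{teo}{Theorem}
\newtheorem{definition}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{oss}{Remark}
\newtheorem{es}[teo]{Example}

\title{Minimality of toric arrangements in any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every toric arrangement, complexified or not, has a minimal complement. More generally, the complement of any finite family of translated algebraic subgroups of $(\C^*)^a\times\C^b$ has a CW model with the least number of cells that its integer homology allows.

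We also determine all connected abelian Lie groups for which the corresponding statements hold.
\end{abstract}

\section*{Introduction}

Let $\A=\{K_1,\dots,K_n\}$ be a family of translates of proper algebraic subgroups of $X=(\C^*)^a\times\C^b$, and let
\[
M(\A):=X\setminus\bigcup\A .
\]
If $b=0$ and all the $K_i$ are hypersurfaces, $\A$ is called a \emph{toric arrangement}.

For a space $M$ with finitely generated homology, write $\beta_k$ for the rank of $H_k(M;\Z)$ and $\tau_k$ for the least number of generators of its torsion subgroup. By Pitcher's inequalities \cite{Pi}, a CW complex homotopy equivalent to $M$ has at least
\[
m_k:=\beta_k+\tau_k+\tau_{k-1}
\]
cells of dimension $k$. We call $M$ \emph{optimal} if one such complex attains this bound for all $k$, and \emph{minimal} if one has exactly $\beta_k$ cells of dimension $k$ for all $k$. Our results are the following.
\begin{itemize}
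\item[(a)] The complement of every toric arrangement is minimal.
\item[(b)] For arbitrary $a$, $b$ and arbitrary codimensions, $M(\A)$ is optimal. In particular, it is minimal if and only if its homology is torsion-free.
\item[(c)] Let $G\neq0$ be a connected abelian Lie group. The analogue of (a) for arrangements in powers of $G$ holds if and only if $G$ is noncompact or a circle. The analogue of (b) holds if and only if $G$ is noncompact and $\dim G\ge2$.
\end{itemize}

\subsubsection*{Background}

\paragraph{Homology.}
Goresky and MacPherson \cite[Part III]{GM} computed the homology of the complement of a subspace arrangement from its intersection poset, by applying stratified Morse theory to the distance from a generic point. For toric arrangements, the Betti numbers were found by Looijenga \cite{Lo} and by De Concini and Procesi \cite{DCP}, and the integer cohomology by Callegaro and Delucchi \cite{CD}. Moci and Pagaria \cite{MP} determined the cohomology groups for subtori of any codimension. Arrangements in powers of a noncompact abelian Lie group were treated by Liu, Tran and Yoshinaga \cite{LTY} and by Bazzocchi, Pagaria and Pismataro \cite{BPP}. Bibby and Ramsey \cite{BR} exhibited abelian arrangements with torsion in cohomology.

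\paragraph{Minimality.}
Simply connected spaces with finitely generated homology are optimal \cite[Proposition 4C.1]{Ha}. In general, homology does not control the number of cells: the complement of the trefoil knot has the homology of a circle and is not minimal.

Complements of complex hyperplane arrangements are minimal by the work of Randell \cite{Ra} and of Dimca and Papadima \cite{DP}. Cohen and Orlik \cite{CO} gave a proof by stratified Morse theory. Adiprasito \cite{Ad} extended the result to real $c$-arrangements, whose members have codimension $c$ and whose intersections have codimension divisible by $c$.

The closest earlier result is that of d'Antonio and Delucchi \cite{dAD}, who proved (a) for \emph{complexified} toric arrangements. These are given by equations $\chi_i=a_i$ with $\chi_i$ a character and $|a_i|=1$. Their proof uses discrete Morse theory on the toric Salvetti complex, whose construction requires this hypothesis. Saini \cite{Sa} reduced the case of linearly independent characters to their theorem. We know of no earlier proof of (a) in general, nor of (b), even for complex subspace arrangements.

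\subsubsection*{Outline}

We adapt the distance function of Goresky and MacPherson, measuring distance only in the noncompact directions of $X$. Each layer of the arrangement then carries one critical torus, and this torus misses all smaller layers. Crossing it attaches the product of the torus with a pair of spaces that depends only on a linear arrangement. We break these pairs into simply connected pieces, and then combine torsion at different primes over the group ring of $\pi_1(M(\A))$. We do not compute the attaching maps of the resulting complex.

\begin{itemize}
\item Section \ref{sec:sub} introduces the local pair of a subspace arrangement.
\item Section \ref{sec:toric} defines admissible arrangements, the class for which we prove optimality.
\item Section \ref{sec:cells} is independent of arrangements and gives a criterion for a space to be optimal.
\item Sections \ref{sec:filt} and \ref{sec:local} verify the global and the local part of the criterion.
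\item Section \ref{sec:min} contains the main theorem and deduces (a) and (b).
\item Section \ref{sec:groups} proves (c). Its examples show that neither condition in the definition of admissibility can be omitted.
\end{itemize}

\section{Arrangements of subspaces}\label{sec:sub}

Dimensions are real, and homology has integer coefficients, unless we say otherwise. An \emph{equivalence} is a weak homotopy equivalence. Two pairs are \emph{equivalent} if they are joined by a zigzag of maps of pairs that are equivalences on both spaces.

\subsection{Generalities}

Let $\B$ be a finite set of proper affine subspaces of a real vector space $N$, with complement $M(\B)$. Its \emph{flats} are the nonempty intersections of its members, including $N$.

\begin{oss}\label{rem:flow}
Call a smooth vector field \emph{adapted} if it is tangent to all flats. The flow of such a field preserves $M(\B)$, and adapted fields can be patched by partitions of unity. If $L(x)$ is the smallest flat through $x$, then every flat meeting a small neighbourhood of $x$ contains $L(x)$.

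We will use flows as follows. If a semiflow on a space $B$ maps $A\subseteq B$ into itself and moves every compact subset of $B$ into $A$, then $A\hookrightarrow B$ is an equivalence.
\end{oss}

\begin{lemma}\label{lem:convex}
If the open convex sets $\Omega\subseteq\Omega'$ meet the same flats, then $M(\B)\cap\Omega\hookrightarrow M(\B)\cap\Omega'$ is an equivalence.
\end{lemma}

\begin{proof}
Choose $x_Y\in Y\cap\Omega$ for each flat $Y$ meeting $\Omega$, and let $\Pi\subset\Omega$ be the convex hull of these points. For $x\in\Omega'$, the field $z\mapsto x_{L(x)}-z$ is adapted near $x$. Patching gives an adapted field $z\mapsto g(z)-z$ on $\Omega'$ with $g(z)\in\Pi$. At time $t\ge0$, the orbit of $z$ lies in $e^{-t}z+(1-e^{-t})\Pi$. So the flow exists for all $t\geq 0$, preserves $\Omega$, and moves compact subsets of $\Omega'$ into $\Omega$.
\end{proof}

\subsection{Local pairs}

\begin{definition}
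A \emph{local arrangement} is a finite set $\B$ of proper linear subspaces of $N$ such that $\{0\}$ is a flat and $\dim Y'\ge\dim Y+2$ for all flats $Y\subsetneq Y'$. A linear form $\ell$ is \emph{generic} if it does not vanish identically on any nonzero flat. For generic $\ell$, the \emph{local pair} of $\B$ is
\[
\PP(\B):=(M,M^-),\qquad M=M(\B),\quad M^-=M\cap\{\ell<0\}.
\]
For $N=0$ this is the pair $(\mathrm{point},\emptyset)$.
\end{definition}

The condition on dimensions is the one defining the $({\ge}2)$-arrangements of \cite{dLS}.

\begin{lemma}\label{lem:indep}
Up to equivalence, $\PP(\B)$ does not depend on $\ell$.
\end{lemma}

\begin{proof}
If $\ell'$ is close to $\ell$, then $\{\ell<0\}$, $\{\ell'<0\}$ and their intersection all meet exactly the nonzero flats. By Lemma \ref{lem:convex}, the two pairs are equivalent. The set of generic forms is connected, being the complement of finitely many subspaces of codimension at least $2$.
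\end{proof}

Let $\Delta(\B)$ be the order complex of the poset of flats other than $\{0\}$ and $N$. We use the convention $\tilde H^{-1}(\emptyset)=\Z$. The next lemma goes back to \cite[Part III]{GM}. We prove it by the method of Ziegler and \v Zivaljevi\'c \cite{ZZ}.

\begin{lemma}\label{lem:GM}
The map $H_*(M)\to H_*(M,M^-)$ is split surjective. If $n=\dim N>0$, then
\[
H_k(M,M^-)\cong\tilde H^{n-2-k}(\Delta(\B)).
\]
\end{lemma}

\begin{proof}
Assume $n>0$. Let $S$ be the unit sphere, and put $S^+=S\cap\{\ell\ge0\}$, $Z=S\cap\bigcup\B$ and $Z^+=Z\cap S^+$. Excision and Alexander duality give
\[
H_k(M,M^-)\cong H_k(S\setminus Z^+,S\setminus S^+)\cong\tilde H_k(S\setminus Z^+)\cong\tilde H^{n-2-k}(Z^+).
\]
They identify $\tilde H_k(M)\to H_k(M,M^-)$ with the restriction $\tilde H^{n-2-k}(Z)\to\tilde H^{n-2-k}(Z^+)$.

The spaces $Z$ and $Z^+$ are equivalent to the homotopy colimits of $Y\mapsto S\cap Y$ and $Y\mapsto S^+\cap Y$ over the proper nonzero flats. These project compatibly to $\Delta(\B)$. The second projection is an equivalence, since each $S^+\cap Y$ is a hemisphere. Thus $Z^+\simeq\Delta(\B)$, and $Z^+\hookrightarrow Z$ has a left homotopy inverse.
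\end{proof}

\section{Toric and abelian arrangements}\label{sec:toric}

\subsection{Admissible arrangements}

Let $X=T\times V$, where $T$ is a compact torus with Lie algebra $\mathfrak t$ and $V$ is a real vector space. We write $p$ for the projection $X\to V$ and for its differential.

\begin{definition}\label{def:adm}
An \emph{arrangement} in $X$ is a finite set $\A$ of proper subsets $K=K^c\times p(K)$, where $K^c$ is a coset of a closed subgroup of $T$ and $p(K)$ is an affine subspace of $V$. Its \emph{layers} are the connected components of the nonempty intersections of its members, including $X$. We call $\A$ \emph{admissible} if all layers $L\subsetneq L'$ satisfy
\[
\text{(A1)}\quad\dim L'\ge\dim L+2,\qquad\qquad\text{(A2)}\quad p(L)\ne p(L').
\]
\end{definition}

There are finitely many layers, each of the form $L=L^c\times p(L)$. By (A1), the complement $M(\A)=X\setminus\bigcup\A$ of an admissible arrangement is connected.

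\begin{es}\label{es:alg}
Every finite family of translates of proper algebraic subgroups of
\[
(\C^*)^a\times\C^b=(S^1)^a\times(\R^a\times\C^b)
\]
is admissible. Indeed, a layer $L$ is a translate of the product of an algebraic subtorus and a complex subspace. If these have complex dimensions $a'$ and $b'$, then $\dim L=2a'+2b'$ and $\dim p(L)=a'+2b'$.
\end{es}

\begin{es}\label{es:G}
Let $G=(S^1)^a\times\R^b$. A \emph{$G$-arrangement} is a finite set of nonempty fibres of homomorphisms $G^d\to G^{k_i}$ given by nonzero integer matrices. We call it \emph{divisorial} if all $k_i=1$. Toric arrangements are the divisorial $\C^*$-arrangements.

Each layer is a coset of a subgroup isomorphic to some $G^j$, and its projection has dimension $bj$. So $G$-arrangements are admissible when $G$ is noncompact and $\dim G\ge2$.
\end{es}

\subsection{Local data}

Let $\A$ be admissible, and let $\vec L\subseteq\mathfrak t\oplus V$ denote the tangent space of a layer or member $L$. For a layer $L$ put
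\[
N_L:=(\mathfrak t\oplus V)/\vec L,\qquad \A[L]:=\{\vec K/\vec L\mid L\subseteq K\in\A\}.
\]
The flats of $\A[L]$ are the spaces $\vec{L'}/\vec L$ for the layers $L'\supseteq L$. By (A1), $\A[L]$ is a local arrangement in $N_L$. We write $\PP_L:=\PP(\A[L])$ and $\Delta_L:=\Delta(\A[L])$. Thus $\Delta_L$ is the order complex of the layers strictly between $L$ and $X$.

Remark \ref{rem:flow} applies in $X$, with layers in place of flats. In particular, if $L(x)$ is the smallest layer through $x$, then a constant vector field tangent to $L(x)$ is adapted near $x$.

\section{Optimal cell structures}\label{sec:cells}

\subsection{Chain complexes over group rings}

A tilde denotes the preimage in the universal cover of the ambient space. The following lemma is a form of Wall's realization theorem \cite{Wa}.

\begin{lemma}\label{lem:wall}
Let $(B,A)$ be a pair of connected CW complexes such that $\pi_1(A)\to\pi_1(B)=\pi$ is an isomorphism. Suppose that $C_*(\tilde B,\tilde A)$ is chain homotopy equivalent to a finite complex $F$ of finitely generated free $\Z\pi$-modules, with $F_k=0$ for $k<2$. Then $(B,A)$ is equivalent to a CW pair $(B',A)$ with $\operatorname{rk}F_k$ relative cells of dimension $k$ for all $k$.
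\end{lemma}

\begin{proof}
If $F=0$, apply Whitehead's theorem. Otherwise let $n$ be least with $F_n\ne0$. By the Hurewicz theorem, $\pi_n(B,A)\cong H_n(F)$. Represent the classes of a basis of $F_n$ by maps $(D^n,S^{n-1})\to(B,A)$. Attach the corresponding cells to $A$ to obtain $A'$, and replace $B$ by the mapping cylinder of $A'\to B$. The hypothesis on fundamental groups holds for $(B,A')$.

The map $F_n=C_*(\tilde A',\tilde A)\to F$ agrees with the inclusion on homology. Since its source is free and concentrated in one degree, it is chain homotopic to the inclusion. Hence $C_*(\tilde B,\tilde A')\simeq F/F_n$, and we conclude by induction on the length of $F$.
\end{proof}

We define $\beta_k$, $\tau_k$ and $m_k$ for finitely generated graded abelian groups as in the introduction.

\begin{lemma}\label{lem:primes}
Let $R=\Z\pi$. Let $F$ be a complex of $R$-modules with a finite filtration by subcomplexes whose quotients are $R\otimes_\Z C_i$, where each $C_i$ is a finite complex of finitely generated free abelian groups. Then $F$ is chain homotopy equivalent to a free complex of rank $m_k\big(\bigoplus_iH_*(C_i)\big)$ in each degree $k$.
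\end{lemma}

\begin{proof}
For coprime positive integers $q,q'$, the matrices $\operatorname{diag}(q,q')$ and $\operatorname{diag}(1,qq')$ are equivalent over $\Z$. We use this and the Smith normal form, and add contractible summands to $F$ and to the $C_i$. We may then assume that each $C_i$ is a direct sum of copies of $\Z$ and of complexes $\Z\xrightarrow{q}\Z$, where $q$ is a prime power or $1$.

Lift these bases to a basis of $F$. The two-term summands in degrees $k+1$ and $k$ give free summands $S_k\subseteq F_{k+1}$ and $T_k\subseteq F_k$ of the same rank $s_k$. Thus
\[
F_k=R^{\beta_k}\oplus T_k\oplus S_{k-1}.
\]
Order the bases according to the filtration. The component $S_k\to T_k$ of the differential is then an upper triangular matrix over $R$, with the integers $q$ on its diagonal.

Suppose that two adjacent diagonal entries satisfy $uq+u'q'=1$ with $u,u'\in\Z$. The entry $x$ in the corner between them equals $q(ux)+(u'x)q'$, so one column operation and one row operation remove it. Integer operations on these two rows and columns now replace $(q,q')$ by $(q',q)$ or by $(1,qq')$, as we choose. The matrix remains upper triangular.

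For each prime, label the diagonal entries divisible by it $1,2,\dots$ from left to right. Give the entries equal to $1$ the label $0$. The largest label is $\tau_k$. We can sort the diagonal by label, since this only requires exchanging adjacent coprime entries. Entries with the same label are then adjacent and pairwise coprime, so we can merge them. Afterwards exactly $s_k-\tau_k$ diagonal entries equal $1$. The principal submatrix on these entries is unitriangular, hence invertible.

Cancel this invertible component by Gaussian elimination. This preserves the chain homotopy type of $F$ and leaves the components $S_j\to T_j$ unchanged for $j\ne k$. After doing so for every $k$, the rank in degree $k$ is $\beta_k+\tau_k+\tau_{k-1}$.
\end{proof}

\subsection{Tame pairs}

We say that $(B,A)$ \emph{arises by attaching} $(P,Q)$ if it is equivalent to $(A'\cup_gP',A')$, where $(P',Q')$ is a CW pair equivalent to $(P,Q)$ and $g:Q'\to A'$ is cellular. By the gluing lemma, any CW models of $(P,Q)$ and of $A$ may be used. If $B=A\cup O$ with $A$ and $O$ open, then $(B,A)$ arises by attaching $(O,O\cap A)$. Products of pairs are formed with CW models.

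\begin{definition}\label{def:tame}
A \emph{block} is a CW pair $(P,Q)$ with $P$ simply connected that has either exactly one relative cell, or finitely many relative cells, all of dimension at least $3$.

A pair is \emph{tame} if it is equivalent to a CW pair $(E,E_0)$ with a filtration $E_0\subseteq\dots\subseteq E_r=E$ such that each $E_i$ is obtained from $E_{i-1}$ by attaching a block $(P_i,Q_i)$ along a cellular map, and
\begin{equation}\label{eq:add}
H_*(E,E_0)\cong\bigoplus_iH_*(P_i,Q_i).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:tame}\leavevmode
\begin{itemize}
\item[(a)] A pair that arises by attaching a finite disjoint union of tame pairs is tame.
\item[(b)] If $(C,B)$ and $(B,A)$ are tame and $H_*(C,A)\cong H_*(C,B)\oplus H_*(B,A)$, then $(C,A)$ is tame.
\item[(c)] The product of a tame pair with $(D^j,S^{j-1})$, or with a compact torus, is tame.
\end{itemize}
\end{lemma}

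\begin{proof}
For (a), push out the filtrations and use excision. For (b), concatenate the filtrations along a cellular equivalence between the two CW models of $B$.

The product of a block with $(D^j,S^{j-1})$ is a block, and both sides of \eqref{eq:add} are shifted by $j$. This proves the first part of (c). For the second, filter the torus by the cells of its standard minimal CW structure, and apply (a), (b) and the K\"unneth formula.
\end{proof}

\begin{teo}\label{teo:criterion}
Let $M$ be a connected space of the homotopy type of a CW complex. If $(M,\emptyset)$ is tame, then $M$ is optimal.
\end{teo}

\begin{proof}
Take $E\simeq M$ as in Definition \ref{def:tame}, and let $R=\Z\pi_1(E)$. Since $P_i$ is simply connected, the map $P_i\to E$ lifts to $\tilde E$. Therefore
\[
C_*(\tilde E_i,\tilde E_{i-1})\cong R\otimes C_*(P_i,Q_i).
\]
Each cell of dimension at most $2$ is the only relative cell of its block. By \eqref{eq:add}, for $k\le2$ the group $H_k(M)$ is free and the skeleton $E^{(2)}$ has exactly $m_k$ cells of dimension $k$.

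The complex $C_*(\tilde E,\tilde E^{(2)})$ is filtered, and its nonzero quotients are the complexes $R\otimes C_*(P_i,Q_i)$ of the remaining blocks. By \eqref{eq:add} and Lemma \ref{lem:primes}, it is homotopy equivalent to a free complex of rank $m_k$ in degrees $k\ge3$ and rank $0$ in lower degrees. Now apply Lemma \ref{lem:wall} to $(E,E^{(2)})$.
\end{proof}

\section{Filtration of the complement}\label{sec:filt}

In this section $\A$ is admissible and $M=M(\A)$.

\subsection{Critical tori}

Fix an inner product on $V$ and a point $c\in V$. For a layer $L$, let $c_L$ be the point of $p(L)$ nearest to $c$. Call $c$ \emph{generic} if
\[
c_L\in p(L')\ \Longrightarrow\ p(L)\subseteq p(L')\qquad\text{for all layers }L,L'.
\]
The map $c\mapsto c_L$ is affine and onto $p(L)$, so this excludes only finitely many proper affine subspaces of $V$. Fix a generic $c$ and put
\[
f(x):=|p(x)-c|^2,\qquad M_t:=M\cap\{f<t\},\qquad C_L:=L^c\times\{c_L\},\qquad t_L:=|c_L-c|^2.
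\]
The function $f$ is proper. A layer $L$ meets $\{f<t\}$ if and only if $t_L<t$. Call $x$ \emph{critical} if $df_x$ vanishes on the tangent space of $L(x)$, that is, if $x\in C_{L(x)}$.

\begin{lemma}\label{lem:crit}
If $x\in C_L$, then $L(x)=L$. If $L\subsetneq L'$, then $c_L\ne c_{L'}$.
\end{lemma}

\begin{proof}
For $x\in C_L$ we have $L(x)\subseteq L$ and $c_L\in p(L(x))$. Genericity gives $p(L(x))=p(L)$, and (A2) gives $L(x)=L$. If $L\subsetneq L'$ and $c_{L'}=c_L$, genericity gives $p(L')\subseteq p(L)$, contradicting (A2).
\end{proof}

Thus the critical set is the disjoint union of the tori $C_L$, and every layer that meets $C_L$ contains $L$.

\subsection{Crossing a critical level}

\begin{prop}\label{prop:cross}
Let $0\le t<t'\le\infty$, and suppose that no $t_L$ lies strictly between $t$ and $t'$. Then $(M_{t'},M_t)$ arises by attaching
\[
\bigsqcup_{t_L=t}C_L\times\PP_L ,
\]
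and $H_*(M_{t'})\to H_*(M_{t'},M_t)$ is split surjective.
\end{prop}

\begin{proof}
\emph{Step 1: coordinates.} Let $t_L=t$. Choose a complement $\mathfrak t'$ of $\mathfrak t\cap\vec L$ in $\mathfrak t$, and put $W=\mathfrak t'\oplus V$. Then $N_L=W/(W\cap\vec L)$. For a small open ball $B$ around $0\in W$, the map $(x,w)\mapsto x+\exp w$ identifies $C_L\times\overline B$ with the closure of an open neighbourhood $U_L$ of $C_L$.

By Lemma \ref{lem:crit}, we may take these closures pairwise disjoint, and so small that $\overline U_L$ meets only the layers $L'\supseteq L$, each in $C_L\times(\overline B\cap\vec{L'})$. In these coordinates
\[
f=t+2\ell(w)+|p(w)|^2,\qquad\ell(w):=\langle c_L-c,p(w)\rangle.
\]
The form $\ell$ vanishes on $W\cap\vec L$. It does not vanish on $W\cap\vec{L'}$ for $L'\supsetneq L$, because $c_{L'}\ne c_L$. So $\ell$ induces a generic form on $N_L$. Let $U$ be the union of the $U_L$ with $t_L=t$.

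\emph{Step 2: a deformation.} Let $x\in\partial U$ satisfy $f(x)=t$, and let $w$ be its coordinate in $W$. The vector $-w$ is tangent to $L(x)$ and points strictly into $U$. Since $2\ell(w)+|p(w)|^2=0$, we have $df_x(-w)=-|p(w)|^2\le0$. As $x$ is not critical, a small perturbation of $-w$ is tangent to $L(x)$, points strictly into $U$ and strictly decreases $f$.

The corresponding constant field is adapted and has these properties near $x$. By compactness, there is $\delta$ with $0<\delta<t'-t$ such that a field of this kind exists near every point of
\[
Z:=\partial U\cap\{t\le f\le t+\delta\}.
\]
Put $U'=U\cap\{f<t+\delta\}$ and $O=\{f<t\}\cup U'$. The open set $O$ misses $Z$ and contains all critical points in $\{f<t'\}$.

On $\{f<t'\}$ we patch three kinds of fields: the zero field on $O$, the fields just found near $Z$, and constant adapted fields strictly decreasing $f$ on neighbourhoods of the remaining points, chosen disjoint from $Z$. The result is an adapted field $\xi$ that points strictly into $U$ along $Z$, with $\xi f\le0$ everywhere and $\xi f<0$ outside $O$.

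Since $f$ is proper, the flow exists for all positive times. An orbit could leave $O$ only through $Z$, so the flow maps $O$ into itself. For $s<t'$, the function $\xi f$ has a negative upper bound on the compact set $\{f\le s\}\setminus O$. Hence $\{f\le s\}$ is moved into $O$ in finite time. It follows that
\[
M_t\cup(M\cap U')=M\cap O\hookrightarrow M_{t'}
\]
is an equivalence. So $(M_{t'},M_t)$ arises by attaching $(M\cap U',M_t\cap U)$.

\emph{Step 3: the attached pair.} Let $M'\subseteq W$ be the preimage of $M(\A[L])$. It is the complement of a linear arrangement with smallest flat $W\cap\vec L$. The part of the attached pair in $U_L$ is $C_L\times(M'\cap\Omega_\delta,M'\cap\Omega_0)$, where
\[
\Omega_s:=\{w\in B\mid 2\ell(w)+|p(w)|^2<s\}.
\]
Both sets are convex. The set $\Omega_\delta$ contains $0$, so it meets all flats. The set $\Omega_0$ lies in $\{\ell<0\}$ and meets every flat on which $\ell\ne0$. By Lemma \ref{lem:convex}, the pair $(M'\cap\Omega_\delta,M'\cap\Omega_0)$ is equivalent to $(M',M'\cap\{\ell<0\})$, and hence to $\PP_L$.

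Finally, by Lemma \ref{lem:GM} and the K\"unneth formula, the map
\[
H_*(M\cap U')\to H_*(M\cap U',M_t\cap U)\cong H_*(M_{t'},M_t)
\]
is split surjective. It factors through $H_*(M_{t'})$, which proves the last claim.
\end{proof}

\begin{cor}\label{cor:filt}
For $0\le s<t\le\infty$,
\[
H_*(M_t,M_s)\cong\bigoplus_{s\le t_L<t}H_*(L)\otimes H_*(\PP_L).
\]
If all the pairs $\PP_L$ in this sum are tame, then $(M_t,M_s)$ is tame.
\end{cor}

\begin{proof}
Subdivide $[s,t]$ at the values $t_L$. For consecutive subdivision points $u<u'$, Proposition \ref{prop:cross} shows that $H_*(M_{u'},M_s)\to H_*(M_{u'},M_u)$ is split surjective. Hence
\[
H_*(M_{u'},M_s)\cong H_*(M_{u'},M_u)\oplus H_*(M_u,M_s).
\]
Both claims follow by induction, using $C_L\simeq L$ and Lemma \ref{lem:tame}.
\end{proof}

\section{The topology of the local pairs}\label{sec:local}

\begin{teo}\label{teo:local}
The local pair of every local arrangement is tame.
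\end{teo}

When all members have codimension $2$, this is a case of Adiprasito's Lefschetz theorem \cite{Ad}. Our proof does not use that theorem. Its inductive step is a counterpart, for complements, of the homotopy complementation formula of Bj\"orner and Walker \cite{BW}.

\subsection{The simply connected case}

\begin{lemma}\label{lem:sc}
If no member of the local arrangement $\B$ has codimension $2$, then $\PP(\B)$ is equivalent to a block.
\end{lemma}

\begin{proof}
Let $n=\dim N$. The case $n=0$ is clear, and otherwise $n\ge3$. If $n=3$, then $\B=\{\{0\}\}$ and the pair is equivalent to $(S^2,\mathrm{point})$.

Let $n\ge4$. All members have codimension at least $3$, so $M$ and $M^-$ are simply connected. A chain of proper nonzero flats has at most $(n-3)/2$ elements, so $\dim\Delta(\B)\le(n-5)/2$. By Lemma \ref{lem:GM}, the homology of $(M,M^-)$ is finitely generated and lies in degrees $k\ge(n+1)/2>2$. Its chain complex is therefore homotopy equivalent to a finite free complex in degrees at least $3$. Apply Lemma \ref{lem:wall} with $\pi=1$.
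\end{proof}

\subsection{Proof of Theorem \ref{teo:local}}

We use induction on $n=\dim N$. By Lemma \ref{lem:sc}, we may assume that some $K\in\B$ has codimension $2$. If $n=2$, the pair is equivalent to $(S^1,\mathrm{point})$ and arises by attaching the block $(D^1,S^0)$. So let $n>2$, and choose a real linear map $h:N\to\C$ with kernel $K$.

If $Y\not\subseteq K$ is a flat, then $Y\cap K$ has codimension at least $2$ in $Y$. Hence $h(Y)=\C$. Call such a flat \emph{small} if $\dim Y=2$ and \emph{large} otherwise. By Lemma \ref{lem:indep}, we may take $\ell=\re h+\varepsilon\ell_1$, with $\ell_1$ generic and $\varepsilon>0$ so small that $\ell$ is generic and
\[
|\ell(x)-\re h(x)|\le|h(x)|/2\qquad\text{on all small flats.}
\]
Let $\Sigma=\{z\in\C\mid\re z>|z|/2\}$. On a small flat, $\ell$ is positive over $\Sigma$ and negative over $-\Sigma$. On a large flat $Y$, the form $\ell$ takes negative values in every fibre of $h$, because it is nonzero on $Y\cap K$.

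For open $O\subseteq\C^*$, put $M_O=M\cap h^{-1}(O)$ and $M_O^-=M_O\cap M^-$. Note that $M=M_{\C^*}$.

\medskip
\emph{Step 1: the slit plane.} Let $\Lambda=\C\setminus[0,\infty)$. It is covered by the upper, left and lower open half-planes, whose nonempty intersections are two quadrants. Each of these five convex sets $O$ meets $-\Sigma$. So $h^{-1}(O)$ and $h^{-1}(O)\cap\{\ell<0\}$ both meet exactly the small and the large flats. By Lemma \ref{lem:convex} and the gluing lemma, $M^-_\Lambda\hookrightarrow M_\Lambda$ is an equivalence. Hence so is $M^-\hookrightarrow M^-\cup M_\Lambda$.

\medskip
\emph{Step 2: closing the slit.} Let $\Sigma_+$ and $\Sigma_-$ be the two components of $\Sigma\cap\Lambda$. Since $M=M_\Lambda\cup M_\Sigma$, Step 1 shows that $(M,M^-)$ arises by attaching
\begin{equation}\label{eq:slit}
(M_\Sigma,\ M_{\Sigma_+}\cup M_\Sigma^-\cup M_{\Sigma_-}).
\end{equation}
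For $O\in\{\Sigma,\Sigma_+,\Sigma_-\}$, the convex set $h^{-1}(O)$ meets exactly the small and the large flats, while $h^{-1}(O)\cap\{\ell<0\}$ meets exactly the large ones. By Lemma \ref{lem:convex}, the inclusions $(M_{\Sigma_\pm},M^-_{\Sigma_\pm})\hookrightarrow(M_\Sigma,M_\Sigma^-)$ are equivalences of pairs.

The second space in \eqref{eq:slit} is equivalent to the homotopy colimit of
\[
M_{\Sigma_+}\leftarrow M^-_{\Sigma_+}\to M^-_\Sigma\leftarrow M^-_{\Sigma_-}\to M_{\Sigma_-}.
\]
We may replace $\Sigma_\pm$ by $\Sigma$ in this diagram, compatibly with the maps to $M_\Sigma$. Thus \eqref{eq:slit} is equivalent to $(M_\Sigma,M^-_\Sigma)\times(D^1,S^0)$. By Lemma \ref{lem:tame}, it remains to show that $(M_\Sigma,M_\Sigma^-)$ is tame.

\medskip
\emph{Step 3: induction.} For every flat $Y\not\subseteq K$ choose $x_Y\in Y\cap h^{-1}(1)$, with $\ell(x_Y)<0$ if $Y$ is large. Fix an inner product on $K$. The affine space $h^{-1}(1)$ has an open ball that contains $x_Y$ for all large $Y$ and whose closure lies in the half-space $\{\ell<0\}$. Let $c$ be its centre and $r_0$ its radius. Choose $r_1>r_0$ such that the concentric ball of radius $r_1$ contains all the $x_Y$.

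Extend the inner product to $N$ by making a fixed complement of $K$ orthogonal to $K$ and giving it a very large norm. The open balls $\Omega_0\subset\Omega_1$ in $N$ with centre $c$ and radii $r_0,r_1$ then satisfy
\[
\overline\Omega_1\subset h^{-1}(\Sigma),\qquad\overline\Omega_0\subset\{\ell<0\}.
\]
All these conditions survive a small displacement of $c$ in $N$. So we may assume that $c$ is generic for the admissible arrangement $\B$ in $X=N$.

By Lemma \ref{lem:convex}, $(M_\Sigma,M_\Sigma^-)$ is equivalent to $(M\cap\Omega_1,M\cap\Omega_0)$. The flats that meet $\Omega_1$ but not $\Omega_0$ are the small ones. Their local arrangements lie in spaces of dimension $n-2$, so their local pairs are tame by induction. By Corollary \ref{cor:filt}, $(M\cap\Omega_1,M\cap\Omega_0)$ is tame. \qed

\section{Minimality of toric arrangements}\label{sec:min}

\begin{teo}\label{teo:main}
The complement of an admissible arrangement $\A$ is optimal. Its homology is
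\begin{equation}\label{eq:hom}
H_k(M(\A))\cong H_k(X)\oplus\bigoplus_{L\ne X}\ \bigoplus_{i+j=k}H_i(L)\otimes\tilde H^{\codim L-2-j}(\Delta_L).
\end{equation}
\end{teo}

\begin{proof}
By Theorem \ref{teo:local} and Corollary \ref{cor:filt}, the pair $(M(\A),\emptyset)=(M_\infty,M_0)$ is tame. Theorem \ref{teo:criterion} gives optimality. The formula follows from Corollary \ref{cor:filt} and Lemma \ref{lem:GM}.
\end{proof}

Formula \eqref{eq:hom} recovers those of \cite{GM} for admissible subspace arrangements and of \cite{MP} for subtori. With Example \ref{es:alg} we obtain statement (b) of the introduction.

\begin{cor}
Let $\A$ be a finite family of translates of proper algebraic subgroups of $(\C^*)^a\times\C^b$. Then $M(\A)$ is optimal, and the following are equivalent:
\begin{itemize}
\item[(i)] $M(\A)$ is minimal;
\item[(ii)] $H_*(M(\A))$ is torsion-free;
\item[(iii)] $H_*(\Delta_L)$ is torsion-free for every layer $L\ne X$.
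\end{itemize}
\end{cor}

Statement (a) is the case $G=\C^*$ of the next corollary. Let $\mu$ be the M\"obius function of the poset of layers, ordered by reverse inclusion.

\begin{cor}\label{cor:min}
Let $G=(S^1)^a\times\R^b$ with $b\ge1$ and $g=a+b\ge2$. The complement of every divisorial $G$-arrangement in $G^d$ is minimal. With $r(L)=(\codim L)/g$, the cells of a minimal complex are counted by
\[
\sum_L|\mu(X,L)|\;t^{(g-1)r(L)}\,(1+t)^{a(d-r(L))}.
\]
In particular, the complement of every toric arrangement is minimal.
\end{cor}

\begin{proof}
Let $L\neq X$. The layers containing $L$ form a geometric lattice of rank $r(L)$: the lattice of flats of the integer vectors defining the members through $L$. By Folkman's theorem \cite{Fo}, $\tilde H^*(\Delta_L)$ is free of rank $|\mu(X,L)|$ and concentrated in degree $r(L)-2$. Apply Example \ref{es:G} and Theorem \ref{teo:main}.
\end{proof}

\section{Application: classification of abelian Lie groups}\label{sec:groups}

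\begin{teo}\label{teo:class}
Let $G\ne0$ be a connected abelian Lie group.
\begin{itemize}
\item[(a)] All divisorial $G$-arrangements have minimal complement if and only if $G$ is noncompact or $G=S^1$.
\item[(b)] All $G$-arrangements have optimal complement if and only if $G$ is noncompact and $\dim G\ge2$. For every other $G$ there is a $G$-arrangement whose complement has torsion-free homology and is not minimal.
\end{itemize}
\end{teo}

\subsection{Divisorial arrangements}

\begin{proof}[Proof of Theorem \ref{teo:class}(a)]
Corollary \ref{cor:min} covers noncompact groups of dimension at least $2$. For $G=\R$, the components of the complement are convex. For $G=S^1$, each component is the quotient of an open convex set by a discrete group of translations, so it is homotopy equivalent to a torus.

Let $G=(S^1)^g$ with $g\ge2$. We give an example with torsion; compare \cite{BR}. In $X=G^2$ take $K_1=\{x=0\}$ and $K_2=\{x+2y=0\}$, both parametrized by $y$, and let $M$ be the complement. Since $K_1\cap K_2$ is finite, duality identifies $H_g(X)\to H_g(X,M)$ with the restriction
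\[
H^g(X)\to H^g(K_1)\oplus H^g(K_2)=\Z^2.
\]
Restricting monomials in the $dx_i$ and $dy_i$ shows that the image is generated by $(1,1)$ and $(0,2)$. The cokernel $\Z/2$ embeds in $H_{g-1}(M)$, so $M$ is not minimal.
\end{proof}

\subsection{A polyhedron with large twisted homology}

If $M$ is minimal, then $\dim H_k(M;\LL)\le\beta_k(M)$ for every complex local system $\LL$ of rank one. We build arrangements that violate this inequality.

Let $P$ be a finite connected simplicial $2$-complex whose fundamental group is the trefoil group $\langle x,y\mid xyx=yxy\rangle$. Let $\phi:P\to S^1$ induce an isomorphism on $H_1$. Let $\LL_0$ be the local system on $\C^*$ with monodromy $e^{2\pi i/6}$. This number is a root of the Alexander polynomial $t^2-t+1$, and Fox calculus gives
\begin{equation}\label{eq:trefoil}
H_1(P)=\Z,\qquad H_1(P;\phi^*\LL_0)=\C.
\end{equation}
Let $I$ be the vertex set of $P$ and $\Gamma$ its $1$-skeleton. Suppose that we are given two finite complexes $A$ and $\Theta$ of the following form.
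\begin{itemize}
\item $A$ is a union of connected subcomplexes $A_e$ with torsion-free homology, one for each edge $e$ of $\Gamma$. There are disjoint nonempty finite sets $A_v$, for $v\in I$, with $A_v\subset A_e$ whenever $v\in e$. For $e\ne e'$, the intersection $A_e\cap A_{e'}$ is $A_v$ if $e$ and $e'$ share the vertex $v$, and is empty otherwise.
\item $\Theta$ is a union of connected subcomplexes $Z_v$ with torsion-free homology, for $v\in I$. Any two of them meet in the same finite set $F$, and $|F|\ge2$.
\end{itemize}
Choose a map $\kappa:A\to\Gamma$ with $\kappa(A_v)=\{v\}$ and $\kappa(A_e)\subseteq e$. Let $B_v$ be the union of the $A_e$ over all edges $e$ in the closed star of $v$ in $P$, and put
\[
U:=\bigcup_{v\in I}B_v\times Z_v\ \subseteq\ A\times\Theta.
\]
We write $\LL$ for $(\phi\kappa)^*\LL_0$ and for its pullback to $U$. It is trivial on each $B_v$, since stars are contractible.

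\begin{lemma}\label{lem:U}
The homology of $U$ is torsion-free, and $\dim H^2(U;\LL)>\beta_2(U)$.
\end{lemma}

\begin{proof}
Let $\hat A$ be obtained from $A$ by attaching a cone over each $B_v$. Then $\kappa$ extends to a map $\hat A\to P$. We claim that this map is an isomorphism on $\pi_1$.

Choose points $a_v\in A_v$ and, for each edge $e=vw$, a path in $A_e$ from $a_v$ to $a_w$. The resulting map $\Gamma\to A$ sends the boundary of each triangle into some $B_v$. So it extends to $\sigma:P\to\hat A$, and $\kappa_*\sigma_*$ is the identity. In $\hat A$, the homotopy class of a path in $A_e$ depends only on its endpoints. Moreover, the class of a path in $A_e$ from a point of $A_v$ to $a_v$ does not depend on the edge $e\ni v$. Hence every loop is homotopic to a product of the chosen paths and their inverses. So $\sigma_*$ is onto, which proves the claim.

Consider the maps $\iota_k:\bigoplus_vH_k(B_v)\to H_k(A)$, with coefficients in $\Z$ or in $\LL$. By the claim and \eqref{eq:trefoil}, $\coker\iota_1=H_1(\hat A)$ is $\Z$ or $\C$, respectively. The Mayer--Vietoris sequence shows that $H_*(A;\Z)$ is torsion-free, and that $H_k(A)=\bigoplus_eH_k(A_e)$ for $k\ge2$ with either coefficients. In particular, $\iota_k$ is onto for $k\ne1$.

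Since $\LL$ is nontrivial, $H_0(A;\LL)=0$. Comparing Euler characteristics gives $\dim H_1(A;\LL)=\beta_1(A)-1$. Thus the rank of $\ker\iota_1$ is larger by one for $\LL$ than for $\Z$.

Let $s=|F|-1$. We have
\[
H_*(U,A\times F)=\bigoplus_vH_*(B_v)\otimes H_*(Z_v,F),\qquad H_j(Z_v,F)\cong\tilde H_j(Z_v)\oplus\tilde H_{j-1}(F).
\]
The connecting map to $H_*(A)\otimes H_0(F)$ vanishes on the terms with $\tilde H_*(Z_v)$. On the others it is, up to sign, $\iota$ tensored with the inclusion $\tilde H_0(F)\subset H_0(F)$. With either coefficients we obtain exact sequences
\[
0\to H_k(A)\oplus(\coker\iota_k)^s\to H_k(U)\to(\ker\iota_{k-1})^s\oplus\bigoplus_v\big(H_*(B_v)\otimes\tilde H_*(Z_v)\big)_k\to0 .
\]
Over $\Z$ the outer terms are torsion-free. For $k=2$, only $\ker\iota_1$ changes rank with the coefficients, so $\dim H_2(U;\LL)=\beta_2(U)+s$. The dual of $\LL$ is its complex conjugate, so $H^2(U;\LL)$ has the same dimension.
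\end{proof}

\subsection{Proof of Theorem \ref{teo:class}(b)}

By Example \ref{es:G} and Theorem \ref{teo:main}, it remains to give examples for compact $G$ and for $G=\R$.

Let $X'$ be an oriented $n$-manifold and $E\subset X'$ a closed subpolyhedron. Suppose that $M=X'\setminus E$ contains a deformation retract of $X'$. Then $H_*(M)\to H_*(X')$ is split surjective, and duality gives
\begin{equation}\label{eq:dual}
H_k(M)\cong H_k(X')\oplus H_c^{n-k-1}(E),
\end{equation}
with coefficients in $\Z$ or in any local system on $X'$. Below, $\mathbf e_v$ denotes the standard basis vector indexed by $v\in I$.

\paragraph{Compact groups.}
Let $G=\R^g/\Z^g$ and $\alpha=(\frac16,0,\dots,0)\in G$. Let $\gamma$ be an integer simplicial $1$-cocycle representing the class of $\phi$. For an edge $e=vw$ put
\[
A_e=\{(x,y)\in G^I\times G\mid x_u=0\text{ for }u\notin e,\ \ x_v+x_w=\alpha,\ \ y=6\gamma(v,w)x_w\}.
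\]
This definition is symmetric in $v$ and $w$, because $6\alpha=0$. Each $A_e$ is a copy of $G$, and these copies meet as required in the points $A_v=\{(\alpha\mathbf e_v,0)\}$.

The pullback of $\LL_0$ under $e^{2\pi iy_1}$ is trivial on each $A_e$, because of the factor $6$. Along the path $x_w=(s/6,0,\dots,0)$, $0\le s\le1$, from $A_v$ to $A_w$, the coordinate $y_1$ winds $\gamma(v,w)$ times around the circle. So this local system restricts to $\LL$ on $A$.

Put $Z_v=\{(z,2z\,\mathbf e_v)\mid z\in G\}\subset G\times G^I$. Any two of these meet in $F=\{(z,0)\mid 2z=0\}$. Thus $U$ is the union of a $G$-arrangement in $X_0=G^{2|I|+2}$, and $\LL$ extends to $X_0$.

The space $G\setminus\{0\}$ deformation retracts onto a nowhere dense subset. Choose distinct points $q_1,\dots,q_m\in G\setminus\{0\}$ outside this subset, and put
\[
X'=X_0\times(G\setminus\{0\}),\qquad E=U\times\{q_1,\dots,q_m\}.
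\]
Then $M=X'\setminus E$ is the complement of a $G$-arrangement in $X_0\times G$, and \eqref{eq:dual} applies. By Lemma \ref{lem:U}, $H_*(M)$ is torsion-free. For $k=n-3$ and $m>\beta_k(X')$,
\[
\dim H_k(M;\LL)\ge m(\beta_2(U)+1)>\beta_k(X')+m\beta_2(U)=\beta_k(M).
\]
So $M$ is not minimal.

\paragraph{The real line.}
Replace $P$ by an iterated barycentric subdivision on which $\phi$ varies very little along edges. Its vertices have a proper colouring $v\mapsto\omega_v\in\{1,i,1+i\}$. Choose $\phi_v\in\mathbb Q(i)$ very close to $\phi(v)$, and define real linear maps $\lambda_1,\lambda_2:\R^I\to\C$ by
\[
\lambda_1(\mathbf e_v)=\omega_v,\qquad\lambda_2(\mathbf e_v)=\phi_v\omega_v .
\]
For an edge $e=vw$, let $A_e$ be the unit circle of the coordinate plane $\R^e$, and let $A_v=\{\pm\mathbf e_v\}$. On $A_e$ we have $\lambda_1\ne0$ and
\[
|\lambda_2/\lambda_1-\phi_v|\le\sqrt2\,|\phi_w-\phi_v|.
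\]
Hence $\lambda_2/\lambda_1$ maps $A$ to $\C^*$ and is homotopic to $\phi\kappa$.

In $\R^I\times\R^I\times\C^3$, with coordinates $(x,u,y_1,y_2,z)$, take the subspaces $\{y_1=0\}$, $\{y_2=0\}$ and $\{z=0\}$. For each vertex $v$ and each edge $e$ in its closed star, take also the subspace
\[
\{x\in\R^e,\ \ y_1=\lambda_1(x),\ \ y_2=\lambda_2(x),\ \ u=(\operatorname{Im}z)\,\mathbf e_v\}.
\]
All these subspaces are rational, so they form an $\R$-arrangement. Its complement is $M=X'\setminus E$, where $X'=\R^I\times\R^I\times(\C^*)^3$ and $E$ is the trace on $X'$ of the subspaces of the second kind.

On $E$ we have $x\ne0$ and $z\ne0$. Rescaling $x$ and $z$ separately gives $E\cong U\times\R^2$, where
\[
Z_v=\{(z,(\operatorname{Im}z)\,\mathbf e_v)\mid |z|=1\},\qquad F=\{(\pm1,0)\}.
\]
The pullback of $\LL_0$ under $y_2/y_1$ extends $\LL$ to $X'$. The deformation retract $\{x=(1,\dots,1)\}$ of $X'$ lies in $M$, so \eqref{eq:dual} applies. By Lemma \ref{lem:U}, $H_*(M)$ is torsion-free. For $k=n-5>3$ we have $H_k(X')=0$ with any coefficients, and therefore
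\[
\dim H_k(M;\LL)=\dim H^2(U;\LL)>\beta_2(U)=\beta_k(M).
\]
So $M$ is not minimal. \qed

\begin{oss}
The examples for compact $G$ with $\dim G\ge2$ satisfy (A1), and the example for $G=\R$ satisfies (A2). Thus Theorem \ref{teo:main} fails if either condition is omitted.
\end{oss}

\end{document}
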